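\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bM}{\overline{M}}
\newcommand{\bW}{\overline{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}

\begin{document}
\title[Divergence of the Chapman-Enskog expansion]{Divergence of the Chapman-Enskog expansion for the Boltzmann equation and the Anderson-Witting model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Chapman-Enskog expansion gives the pressure tensor and the heat flux of a gas as power series in the Knudsen number. We prove that these series diverge factorially for the nonlinear Boltzmann equation with hard spheres or cutoff hard potentials. This happens wherever the corresponding Navier-Stokes term is nonzero, except for a set of values of $\operatorname{div}u$ of Hausdorff dimension zero. For hard spheres and analytic fields the growth is exactly factorial, and the Hilbert expansion diverges as well. We also prove generic factorial divergence for the relativistic Anderson-Witting model.
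\end{abstract}
\maketitle

\section{Introduction}
The main object of this paper is the Boltzmann equation with Knudsen number $\eps$:
\begin{equation}\label{BE}
\eps\,(\partial_tF+v\cdot\nabla_xF)=Q(F,F),\qquad x,v\in\R^3 .
\end{equation}
The collision operator is
$$
Q(F,G)=\frac12\int_{\R^3\times\mathbb S^2}|v-v_*|^\gamma\, b(\cos\vartheta)\big(F'G_*'+G'F_*'-FG_*-GF_*\big)\,d\omega dv_*,
$$
where $v'=v-((v-v_*)\cdot\omega)\omega$, $v_*'=v+v_*-v'$, and $\vartheta$ is the angle between $\omega$ and $v-v_*$. We assume that $0\le\gamma\le1$, that $b$ is even, and that $0<b(z)\le C|z|$ for $z\ne0$. Hard spheres correspond to $\gamma=1$ and $b(z)=|z|$. The macroscopic fields $W=(\rho,u,\theta)$ of $F$ and the associated Maxwellian are
$$
\big(\rho,\ \rho u,\ \rho|u|^2+3\rho\theta\big)=\int_{\R^3}(1,v,|v|^2)F\,dv,\qquad M_W=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-\frac{|v-u|^2}{2\theta}}.
$$

The Chapman-Enskog method \cite{CC} seeks a solution that is determined by its own macroscopic fields:
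\begin{equation}\label{CE}
F\sim M_W+\sum_{n\ge1}\eps^nF_n[W].
\end{equation}
The value of $F_n[W]$ at $x$ is a polynomial in the spatial derivatives of $W$ at $x$. We recall its construction in Section 3.2. With $c=v-u$, the coefficients of the pressure tensor and of the heat flux are
$$
\mathsf P_n[W]=\int_{\R^3}c\otimes c\,F_n[W]\,dv,\qquad \mathsf q_n[W]=\frac12\int_{\R^3}|c|^2c\,F_n[W]\,dv.
$$
For $n=1$ one finds the laws of Navier-Stokes and Fourier,
\begin{equation}\label{NS}
\mathsf P_1=-2\eta\,\sigma,\qquad \mathsf q_1=-\kappa\nabla\theta,\qquad \eta,\kappa>0,
\end{equation}
where the shear $\sigma$ is the symmetric traceless part of $\nabla u$. The next two orders are the Burnett and super-Burnett terms. The question we address is whether $\sum\eps^n\mathsf P_n$ and $\sum\eps^n\mathsf q_n$ converge.

We ask the same question for the Anderson-Witting model \cite{AW}:
\begin{equation}\label{AW}
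\eps\,(\partial_tF+\hat q\cdot\nabla_xF)=\frac{U_\mu q^\mu}{q^0}\big(J(F)-F\big),\qquad J(F)=\frac{\mathsf n\,e^{-\beta U_\mu q^\mu}}{\int_{\R^3}e^{-\beta q^0}dq}.
\end{equation}
Here $q^0=\sqrt{1+|q|^2}$, $\hat q=q/q^0$, $U^\mu=(\sqrt{1+|U|^2},U)$, and the signature is $(+,-,-,-)$. Let $N^\mu=\int q^\mu F\,dq/q^0$ and $T^{\mu\nu}=\int q^\mu q^\nu F\,dq/q^0$. The fields $W=(\mathsf n,U,\beta)$ are fixed by the Landau-Lifshitz conditions
\begin{equation}\label{LL}
N^\mu U_\mu=\mathsf n,\qquad T^{\mu\nu}U_\nu=\mathsf n\,\widetilde e(\beta)\,U^\mu,\qquad \widetilde e(\beta)=\frac{K_1(\beta)}{K_2(\beta)}+\frac3\beta,
\end{equation}
where $K_1,K_2$ are the modified Bessel functions. The expansion \eqref{CE}, with the J\"uttner distribution in place of $M_W$, gives the \emph{gradient expansion} $\sum\eps^nT_n^{\mu\nu}[W]$ of the energy-momentum tensor. We evaluate it in the local rest frame.

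The statements below use the following conventions.
\begin{itemize}
\item Densities and temperatures are positive. Unless another point is named, $F_n[W]$ and its moments are evaluated at $x=0$.
\item For a sequence $(c_n)$ of numbers, vectors or matrices we set
$$
\Lambda(c_n)=\limsup_{n\to\infty}\big(|c_n|/n!\big)^{1/n}.
$$
If $\Lambda(c_n)>0$, then $\sum\eps^nc_n$ diverges for every $\eps\neq0$, and we say that it \emph{diverges factorially}.
\item $\capa$ denotes logarithmic capacity. A Borel set $E\subset\R$ has Lebesgue measure at most $4\capa E$, and it has Hausdorff dimension zero if $\capa E=0$ \cite{Ra,Ts}.
\item $\langle v\rangle=\sqrt{1+|v|^2}$ and $\|F\|_*=\int\langle v\rangle^3|F|\,dv$.
\end{itemize}

Our main theorem is the following.

\begin{theorem}\label{main1}
Consider \eqref{BE}. Let $W=(\rho,u,\theta)$ be smooth near the origin, and let $\phi$ be a smooth vector field with $\phi(x)=x+O(|x|^3)$. Put
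$$
W_a=(\rho,\,u+a\phi,\,\theta)\quad(a\in\R),\qquad \tau_1=\frac{\eta}{\rho\theta}\Big|_{x=0},\qquad \tau_2=\frac{2\kappa}{5\rho\theta}\Big|_{x=0}.
$$
\begin{enumerate}
\item If $\sigma(0)\ne0$, then for every $r>0$,
$$
\capa\big\{a\in\R:\ \Lambda(\mathsf P_n[W_a])<r\big\}\le\frac{r}{(2+\gamma)\tau_1}.
$$
In particular, $\sum\eps^n\mathsf P_n[W_a]$ diverges factorially for all $a$ outside a set of Hausdorff dimension zero.
\item If $\nabla\theta(0)\neq0$, the same holds with $\mathsf q_n$ and $\tau_2$ in place of $\mathsf P_n$ and $\tau_1$.
\item Fix $K\ge1$. For almost every $W$ whose components are trigonometric polynomials of degree at most $K$, both series diverge factorially at almost every point of $\mathbb T^3=(\R/2\pi\mathbb Z)^3$.
\end{enumerate}
\end{theorem}

For hard spheres the factorial rate is exact, and the divergence passes to the Hilbert expansion.

\begin{theorem}\label{main2}
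Consider hard spheres, and let $W$ be real analytic near the origin. Let $\sum\eps^nH_n(t,x,v)$ be the Hilbert expansion with $H_0|_{t=0}=M_W$ whose higher terms carry no mass, momentum or energy at $t=0$. There are a ball $\mathcal O\subset\R^4$ centered at the origin and a constant $C$ such that:
\begin{enumerate}
\item $\|H_n(t,x)\|_*\le C^{n+1}n!$ on $\mathcal O$, and $H_n(0,0)=F_n[W]$ for $n\geq1$. Hence $\Lambda(\mathsf P_n[W])$ and $\Lambda(\mathsf q_n[W])$ are finite.
\item If one of these two numbers is positive, then $\Lambda(\|H_n(t,x)\|_*)>0$ for almost every $(t,x)\in\mathcal O$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main3}
Consider \eqref{AW}. Let $W$ be smooth near the origin with $U(0)=0$, and let $0<\delta<1$. Let $\xi_1,\xi_2,\dots$ be independent and uniformly distributed in $[-1,1]$. Define $W_\xi$ by adding $\sum_{j\ge1}\xi_j(\delta\sin x_1)^j$ to the component $U^3$. Then $\Lambda(T_n^{13}[W_\xi])>0$ almost surely. If $W$ is real analytic, then also $\Lambda(T^{\mu\nu}_n[W_\xi])<\infty$.
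\end{theorem}

Theorem \ref{main1} applies even to affine fields, so the divergence is not inherited from the growth of high derivatives of $W$. The exceptional set cannot be removed in general, since the pressure series converges for Maxwell molecules in simple shear flow \cite{TM}. We do not prove an upper bound for $\gamma<1$. Theorem \ref{main3} is weaker than Theorem \ref{main1} in that it uses infinitely many parameters, and we have no analogue of Theorem \ref{main1} (3) for \eqref{AW}.

The question of convergence is as old as the expansions themselves \cite{Hi,CC}; see \cite{Gr1,TM} and the survey \cite{GK}. The rigorous hydrodynamic limits, such as \cite{Ca} and its relativistic counterparts \cite{SS,WX}, keep a fixed number of terms and do not decide it. For the \emph{linearized} hard-sphere equation, McLennan \cite{McL} proved convergence at small wave numbers. In particular the linearized series converges for trigonometric polynomials when $\eps$ is small, and Theorem \ref{main1} (3) shows that the nonlinearity destroys this. The closest earlier results are those of Santos, Brey and Dufty \cite{SBD} and Santos \cite{Sa}, who found divergence for the BGK model in uniform shear flow and in uniform longitudinal flow. For a linear BGK model see \cite{KK}. Apart from Maxwell molecules, whose moment equations can be solved in special flows \cite{TM}, we know of no earlier proof of divergence for \eqref{BE}. We know of none, for any kernel, that covers nonlinear flows without symmetry.

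In the relativistic case, factorial growth was found by high-order computations for the Anderson-Witting model in Bjorken flow \cite{DN,HKSS}. The linear theory is studied in \cite{Ga,H1}. Numerical evidence for divergence in less symmetric nonlinear flows of Israel-Stewart type fluids is given in \cite{H2}.

For \eqref{AW} we use the linearization of Hwang and Yun \cite{HY}. They recover the equilibrium parameters from the moments of $F$, and thereby write the collision term as $(P-I)f$ plus higher order terms, with $P$ an orthogonal projection. We expand the collision terms of both equations to all orders and allow the collision rate to depend on time. One coefficient of the $n$-th term can then be computed in closed form. For $L=P-I$ it is visibly of size $n!$. For the Boltzmann operator the same is true because $-L$ is nonnegative and self-adjoint.

Three further ingredients are borrowed. The projective change of variables of \cite{Ni,BI} turns an isotropic expansion of the gas into a time-dependent collision rate. The use of potential theory to pass from one large coefficient to generic divergence comes from the theory of normal forms \cite{Il,PM}. Gevrey bounds by majorants are standard in singular perturbation theory \cite{CRSS}. We also note that linear response on an expanding background was used to exhibit a divergent gradient series in a holographic model in \cite{BHN}.

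Section 2 collects facts about $Q$ and two lemmas from potential theory. Section 3 linearizes both equations and constructs the expansion. Section 4 bounds its coefficients from below and above, and Section 5 proves the theorems.

\section{Preliminaries}
Fix a Maxwellian $\bM$, put $\mu=\sqrt{\bM}$, and let $\mathcal H=L^2(\bM^{-1}dv)$ with inner product $\langle\cdot,\cdot\rangle$. Let $P$ be the orthogonal projection of $\mathcal H$ onto the span of $\bM$, $v_j\bM$ and $|v|^2\bM$, and let $L=2Q(\bM,\cdot)$. We write
$$
|\varphi|_k=\sup_v\langle v\rangle^k|\varphi(v)|,\qquad X_k=\{\mu\varphi:\ |\varphi|_k<\infty\},\qquad X=\mu\,\mathcal S(\R^3),
$$
where $\mathcal S$ is the Schwartz space. The following facts are classical.

\begin{lemma}\cite{Gr2,Gl}\label{Grad}
The operator $L$ is self-adjoint and nonpositive on $\mathcal H$. Its kernel is $P\mathcal H$, and it has a bounded inverse on $(I-P)\mathcal H$. Moreover $L=-\nu+\mathcal K$, where $\nu(v)$ is comparable to $\langle v\rangle^\gamma$, and $\mathcal K$ is bounded from $\mathcal H$ to $X_0$ and from $X_k$ to $X_{k+1}$ for $k\ge0$.
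\end{lemma}

Throughout, $L^{-1}$ denotes this inverse, extended by zero on the range of $P$.

\begin{lemma}\label{space}
For integers $k\geq2$, the maps $Q:X_{k+\gamma}\times X_{k+\gamma}\to X_k$ and $L^{-1}:X_k\to X_{k+\gamma}$ are bounded. The space $X$ is stable under $Q$, $L^{-1}$, $\partial_{v_j}$ and multiplication by $v_j$.
\end{lemma}
\begin{proof}
Set
$$
\mathcal T(\psi,\varphi,\tilde\varphi)=\int|v-v_*|^\gamma b\;\psi(v_*)\big(\varphi'\tilde\varphi'_*-\varphi\tilde\varphi_*\big)\,d\omega dv_* .
$$
Then $2\mu^{-1}Q(\mu\varphi,\mu\tilde\varphi)=\mathcal T(\mu,\varphi,\tilde\varphi)+\mathcal T(\mu,\tilde\varphi,\varphi)$. Since $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$, we have
\begin{equation}\label{tri}
|\mathcal T(\psi,\varphi,\tilde\varphi)|_k\le C|\psi|_5\,|\varphi|_{k+\gamma}\,|\tilde\varphi|_{k+\gamma},
\end{equation}
which is the bound for $Q$. The form $\mathcal T$ commutes with the translations $S_h\varphi=\varphi(\cdot+h)$. It therefore obeys the Leibniz rule, and $Q(X,X)\subset X$.

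If $g\in X_k\subset\mathcal H$ and $f=L^{-1}g$, then $\nu f=\mathcal Kf-(I-P)g$. Lemma \ref{Grad} places $f$ successively in $X_0,X_1,\dots,X_k$ and $X_{k+\gamma}$, with bounds. Hence $\mathcal A=\mu^{-1}(L-P)\mu$ is an isomorphism from the space with norm $|\cdot|_{k+\gamma}$ onto the space with norm $|\cdot|_k$.

The operator $\mathcal A_h=S_h\mathcal AS_{-h}$ is obtained from $\mathcal A$ by translating the Schwartz functions that define it. By \eqref{tri}, it is smooth in $h$ in operator norm. If $\mathcal A\varphi=\psi\in\mathcal S$, then $S_h\varphi=\mathcal A_h^{-1}S_h\psi$ is smooth in $h$ for every norm $|\cdot|_k$. Thus $\varphi\in\mathcal S$, and $L^{-1}X\subset X$. The last two assertions are clear.
\end{proof}

\begin{lemma}\label{poly}
Let $p_n$ be a polynomial of degree $n-1$ with leading coefficient $\ell_n$, and suppose that $\liminf(|\ell_n|/n!)^{1/n}\ge\Lambda_0>0$. Then $\capa\{a\in\R:\Lambda(p_n(a))<r\}\le r/\Lambda_0$ for every $r>0$.
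\end{lemma}
\begin{proof}
The set in question lies in the increasing union of the compact sets
$$
E_N=\{a\in\R:\ |p_n(a)|\le r^nn!\ \text{ for all }n\ge N\},\qquad N\ge2.
$$
The set $\{z\in\mathbb C:|p_n(z)|\le s\}$ has capacity $(s/|\ell_n|)^{1/(n-1)}$, and capacity is continuous along increasing unions of Borel sets \cite[Chapter 5]{Ra}. Taking $s=r^nn!$ and letting $n\to\infty$ gives $\capa E_N\le r/\Lambda_0$. Now let $N\to\infty$.
\end{proof}

\begin{lemma}\label{spread}
Let $f_n$ be holomorphic on a ball of $\mathbb C^d$ centered at $0$, with $|f_n|\le C^{n+1}n!$ and $\Lambda(f_n(0))>0$. Then $\Lambda(f_n(z))>0$ for almost every real $z$ in the ball.
\end{lemma}
\begin{proof}
By polar coordinates it suffices to treat $d=1$. Suppose the conclusion fails. By Egorov's theorem there is a compact set $E\subset\R\setminus\{0\}$ of positive measure in the disc such that $\delta_n=\sup_E(|f_n|/n!)^{1/n}\to0$. Since $E$ is not polar, its harmonic measure $h$ at $0$, relative to the disc minus $E$, is positive. The two-constants theorem \cite[Chapter 4]{Ra} gives
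$$
(|f_n(0)|/n!)^{1/n}\le\delta_n^{\,h}\,C^{(1+1/n)(1-h)}\longrightarrow0,
$$
which is a contradiction.
\end{proof}

\section{Linearization}
We treat the two equations together. Let $V$ stand for $v$ or $\hat q$, and put $D=\partial_t+V\cdot\nabla_x$. Let $\mathcal C(F)$ be the right-hand side of \eqref{BE} or \eqref{AW}. We write $\mathcal W(F)$ for the macroscopic fields of $F$, and $M_W$ for the equilibrium with fields $W$. Fix a state $\bW$, with $U=0$ in the relativistic case, and set
$$
\bM=M_{\bW},\qquad \ell=\partial_WM_W\big|_{W=\bW}.
$$
Let $P$ be the projection onto the range of $\ell$ whose kernel consists of the functions without mass, momentum or energy. For \eqref{BE} this is the projection of Section 2, and $X$ is as defined there. For \eqref{AW} we take $X=L^1(q^0dq)$.

\subsection{Determination of the macroscopic fields}
For \eqref{AW}, the first order part of the next proposition is the linearization of \cite[Section 3]{HY}. That paper uses an explicit formula for $U^\mu$ which agrees with \eqref{LL} to first order.

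\begin{proposition}\label{lin}
For $F=\bM+f$ near $\bM$ the following hold, with $j$-linear maps $\Psi_j:X^j\to PX$ and $\Gamma_j:X^j\to(I-P)X$.
\begin{enumerate}
\item The condition $\mathcal W(F)=W$ is equivalent to
$$
Pf=\ell(W-\bW)+\Psi(f),\qquad\Psi(f)=\sum_{j\ge2}\Psi_j(f,\dots,f).
$$
\item $\mathcal C(F)=Lf+\Gamma(f)$ with $\Gamma(f)=\sum_{j\ge2}\Gamma_j(f,\dots,f)$. Moreover $PL=LP=0$, and $L$ is a bijection of $(I-P)X$. For \eqref{AW}, $L=P-I$.
\item For hard spheres and for \eqref{AW}, there are a norm on $X$ and a constant $C_0$ such that $L^{-1}$, $L^{-1}V_i$ and $PV_i$ have norm at most $C_0$, while $\Psi_j$ and $L^{-1}\Gamma_j$ have norm at most $C_0^j$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) For \eqref{BE}, $\mathcal W$ is an analytic function of the five conserved moments.

For \eqref{AW}, the matrix $T^\mu{}_\nu$ of $\bM$ has the simple eigenvalue $\mathsf n\widetilde e$ and the triple eigenvalue $-\mathsf n/\beta$. So $U$ and $\mathsf n\widetilde e$ are analytic functions of $T^{\mu\nu}$ nearby. Since $\widetilde e\,'<0$ by \cite[Lemma 3.1]{HY}, the fields $\mathcal W$ are analytic in $(N^\mu,T^{\mu\nu})$, and these are bounded linear functionals on $X$. Differentiating \eqref{LL} at $\bM$ in the direction $f$, we find
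$$
d\mathsf n=\int f\,dq,\qquad d(\mathsf n\widetilde e)=\int q^0f\,dq,\qquad \mathsf n\big(\widetilde e+\beta^{-1}\big)\,dU=\int qf\,dq.
$$

In both cases, then, $\mathcal W'(\bM)$ vanishes on the kernel of $P$. Together with $\mathcal W(M_W)=W$ this gives $\ell\,\mathcal W'(\bM)=P$. Applying the injective map $\ell$ to the Taylor series of $\mathcal W$ proves (1).

(2) For \eqref{BE} this is Lemma \ref{space}, with $\Gamma(f)=Q(f,f)$. For \eqref{AW}, the map $W\mapsto M_W\in X$ is analytic, and hence so is
$$
\mathcal C(F)=(U^0-U\cdot\hat q)\big(M_{\mathcal W(F)}-F\big).
$$
Its derivative at $\bM$ is $\ell\,\mathcal W'(\bM)-I=P-I$. The conditions \eqref{LL} say that $\mathcal C(F)$ has no mass, momentum or energy, so $P\mathcal C(F)=0$.

(3) For hard spheres use the norm of $X_3$. Both $V_i$ and $Q$ map into $X_2$, and $L^{-1}$ and $P$ map $X_2$ to $X_3$. For \eqref{AW} use the norm of $X$ and $|\hat q|\le1$. The bounds $C_0^j$ follow from Cauchy's estimates.
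\end{proof}

\subsection{Normal solutions}
Let $X[[t,x,\eps]]$ be the space of formal power series with coefficients in $X$. We identify smooth fields $W(x)$ with their Taylor series at $0$, and take $\bW=W(0)$. We also allow a collision rate $\chi(t)$, which is a power series with $\chi(0)=1$.

\begin{proposition}\label{normal}
There is a unique $F\in X[[t,x,\eps]]$ with constant term $\bM$ such that
\begin{equation}\label{formal}
\eps DF=\chi(t)\,\mathcal C(F),\qquad \mathcal W(F)\big|_{t=0}=W(x).
\end{equation}
Give $\partial^\alpha W(0)$ the weight $|\alpha|\geq1$ and $\chi^{(j)}(0)$ the weight $j\geq1$. Then each coefficient of $F$ of total degree $d$ is a polynomial in these quantities, homogeneous of weight $d$. The part of $F$ that is linear in $W-\bW$ is the unique series $g$ without constant term such that
\begin{equation}\label{linear}
\eps Dg=\chi(t)Lg,\qquad Pg|_{t=0}=\ell(W-\bW).
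\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{lin}, the problem \eqref{formal} for $f=F-\bM$ is equivalent to
\begin{align}
(I-P)f&=L^{-1}\big(\eps\chi^{-1}Df-\Gamma(f)\big),\label{a}\\
\partial_tPf&=-P(V\cdot\nabla_xf),\label{b}\\
Pf|_{t=0}&=\ell(W-\bW)+\Psi(f)|_{t=0}.\label{c}
\end{align}
Order the monomials $t^ix^\alpha\eps^n$ lexicographically by $(d,n,i)$, where $d=i+|\alpha|+n$.

The operator $\eps D$ preserves $d$ and raises $n$ by one. Since $f$ has no constant term, the coefficients of $\Gamma(f)$ and $\Psi(f)$ of degree $d$ involve only coefficients of $f$ of lower degree. So \eqref{a} expresses the $(I-P)$-part of each coefficient through earlier coefficients. The $P$-part is expressed through earlier coefficients by \eqref{c} if $i=0$, and by \eqref{b} if $i\geq1$.

This proves existence and uniqueness, and the homogeneity follows by the same induction. Keeping only the terms linear in $W-\bW$ removes $\Gamma$ and $\Psi$, which gives \eqref{linear}.
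\end{proof}

We call $F$ the \emph{normal solution} with data $W$ and rate $\chi$. For $\chi=1$ it is the Taylor series of the Hilbert expansion. It also contains the Chapman-Enskog coefficients. Indeed, the construction in \cite{CC} inserts \eqref{CE} into the equation and eliminates time derivatives by means of the conservation laws, which take the form $\partial_tW^\eps=\sum\eps^n\mathcal E_n[W^\eps]$. Solving these in power series with $W^\eps|_{t=0}=W$, and substituting the result in \eqref{CE}, produces a solution of \eqref{formal}. By uniqueness,
\begin{equation}\label{ident}
F\big|_{t=0,\,x=0}=\bM+\sum_{n\ge1}\eps^nF_n[W]\qquad\text{when }\chi=1.
\end{equation}
The reader may take \eqref{ident} as the definition of $F_n[W]$.

\subsection{Expansion of the gas as a change of the collision rate}
\begin{lemma}\label{proj}
Consider \eqref{BE}. Let $G$ be the normal solution with data $(\rho,u,\theta)$ and rate $\chi(t)=(1-at)^{1+\gamma}$. Then
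$$
F(t,x,v)=G(s,y,w),\qquad s=\frac{t}{1+at},\quad y=\frac{x}{1+at},\quad w=(1+at)v-ax,
$$
is the normal solution with data $(\rho,u+ax,\theta)$ and rate $1$. In particular, $F$ and $G$ coincide at $t=0$, $x=0$.
\end{lemma}
\begin{proof}
The substitution is well defined in $X[[t,x,\eps]]$, because $X$ is stable under $\partial_{v_j}$ and $v_j$. On a line $x=x_0+tv$ we have $w=v-ax_0$ and $y=x_0+sw$, while $ds/dt=(1+at)^{-2}$. Combining this with the translation invariance and the homogeneity of $Q$, we get
$$
DF=(1+at)^{-2}(\partial_s+w\cdot\nabla_y)G,\qquad Q(F,F)=(1+at)^{-3-\gamma}Q(G,G).
$$
These identities hold for smooth functions of $(t,x)$ with values in $\mathcal S$. They pass to formal series by truncation. Since $1-as=(1+at)^{-1}$, the equation for $G$ becomes $\eps DF=Q(F,F)$. Finally, $F(0,x,v)=G(0,x,v-ax)$ has the fields $(\rho,u+ax,\theta)$.
\end{proof}

\section{Estimates on the coefficients}
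\subsection{Lower bounds}
We first compute one coefficient exactly. Put
$$
\Phi_j=\ell\,\partial_jW(0),\qquad \Sigma=(I-P)(V\cdot\Phi),\qquad \Pi_n(m)=\prod_{j=1}^{n-1}(jm-1).
$$

\begin{proposition}\label{top}
Let $G$ be the normal solution with data $W$ and rate $\chi(t)=(1-at)^{m-1}$. For $n\ge1$, the coefficient of $\eps^n$ in $G|_{t=0,x=0}$ is a polynomial in $a$ of the form
$$
a^{n-1}\,\Pi_n(m)\,L^{-n}\Sigma+\text{terms of degree at most }n-2.
$$
\end{proposition}
\begin{proof}
By Proposition \ref{normal} this coefficient is homogeneous of weight $n$, and $a$ has weight one. The term in $a^n$ contains no derivative of $W$. It therefore vanishes, because $G=\bM$ for constant data.

The term in $a^{n-1}$ is linear in $\nabla W(0)$ and contains no other derivative. So it can be read off from the solution of \eqref{linear} with $Pg|_{t=0}=x\cdot\Phi$. We look for this solution in the form
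$$
g=x\cdot\Phi-t\,P(V\cdot\Phi)+\sum_{n\ge1}\eps^nh_n(t),\qquad Ph_n=0.
$$
Then $Dg=\Sigma+\sum\eps^n\partial_th_n$ and $Lg=\sum\eps^nLh_n$. Hence \eqref{linear} is equivalent to
$$
h_1=\chi^{-1}L^{-1}\Sigma,\qquad h_{n+1}=\chi^{-1}L^{-1}\partial_th_n .
$$
Since $\chi^{-1}\partial_t(1-at)^{1-nm}=a(nm-1)(1-at)^{1-(n+1)m}$, induction gives
$$
h_n(t)=a^{n-1}\,\Pi_n(m)\,(1-at)^{1-nm}L^{-n}\Sigma.
$$
It remains to set $t=0$.
\end{proof}

For a relaxation operator $L=P-I$ we have $L^{-n}\Sigma=(-1)^n\Sigma$, and the factorial growth is evident. The next lemma shows that no cancellation occurs for the Boltzmann operator either. In that case, differentiating the Maxwellian gives $\Sigma=\Sigma_1+\Sigma_2$ with
$$
\Sigma_1=\frac{\sigma:(c\otimes c)}{\theta}\,\bM,\qquad \Sigma_2=\Big(\frac{|c|^2}{2\theta}-\frac52\Big)\frac{c\cdot\nabla\theta}{\theta}\,\bM,
$$
where all fields are evaluated at $0$.

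\begin{lemma}\label{jensen}
For $i=1,2$ and $n\ge1$ we have $(-1)^n\langle\Sigma_i,L^{-n}\Sigma\rangle\ge\tau_i^n\langle\Sigma_i,\Sigma_i\rangle$.
\end{lemma}
\begin{proof}
The operator $L$ commutes with the reflection $c\mapsto-c$, under which $\Sigma_1$ is even and $\Sigma_2$ is odd. So we may replace $\Sigma$ by $\Sigma_i$, and we may assume $\Sigma_i\ne0$. For $f\in(I-P)X$,
\begin{equation}\label{moments}
\sigma:\int c\otimes c\,f\,dv=\theta\langle\Sigma_1,f\rangle,\qquad \nabla\theta\cdot\frac12\int|c|^2c\,f\,dv=\theta^2\langle\Sigma_2,f\rangle .
\end{equation}
Gaussian integration gives $\langle\Sigma_1,\Sigma_1\rangle=2\rho|\sigma|^2$ and $\langle\Sigma_2,\Sigma_2\rangle=5\rho|\nabla\theta|^2/(2\theta)$. Taking $f=F_1[W]=L^{-1}\Sigma$ in \eqref{moments} and using \eqref{NS}, we obtain
$$
\langle\Sigma_i,(-L)^{-1}\Sigma_i\rangle=\tau_i\langle\Sigma_i,\Sigma_i\rangle .
$$
Thus the normalized spectral measure of the nonnegative operator $(-L)^{-1}$ at $\Sigma_i$ has mean $\tau_i$. By Jensen's inequality its $n$-th moment is at least $\tau_i^n$.
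\end{proof}

Lemma \ref{proj} has no analogue for \eqref{AW}, so there we use a different coefficient. Let $c_0=\beta\int(q^3)^2\bM\,dq$. Let $\varpi$ be the law of $\hat q^1$ under the probability measure $c_0^{-1}\beta(q^3)^2\bM\,dq$. It is an even measure on $(-1,1)$ which charges every subinterval. By the implicit function theorem, the relation
\begin{equation}\label{disp}
\int\frac{d\varpi(s)}{1+\lambda(z)+zs}=1,\qquad\lambda(0)=0,
\end{equation}
defines an analytic function $\lambda(z)=\sum\lambda_jz^j$ near $0$. The $\lambda_j$ are the free cumulants of $\varpi$ in the sense of \cite{Vo}; compare the BGK computation in \cite{KK}.

\begin{lemma}\label{shear}
For \eqref{AW} and $n\geq1$, we have
$$
T^{13}_n[W]=-c_0\lambda_{n+1}\,\partial_1^nU^3(0)+\text{terms that do not contain }\partial_1^nU^3(0).
$$
Moreover, $\limsup|\lambda_n|^{1/n}>0$.
\end{lemma}
\begin{proof}
By homogeneity, $\partial_1^nU^3(0)$ appears only linearly and with a constant coefficient. We find this coefficient from \eqref{linear}, with $\chi=1$ and the perturbation $e^{kx_1}-1$ of $U^3$. Put $z=\eps k$ and
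$$
g=\beta q^3\bM\left(\frac{e^{kx_1+t\lambda(z)/\eps}}{1+\lambda(z)+z\hat q^1}-1\right).
$$
By \eqref{disp} and parity in $q^3$, we have $Pg=\beta q^3\bM\,(e^{kx_1+t\lambda(z)/\eps}-1)$. It follows that $\eps Dg=Pg-g$, so $g$ is the required solution. At $t=0$, $x=0$, the relation \eqref{disp} gives
$$
\int\hat q^1q^3g\,dq=c_0\int\frac{s\,d\varpi(s)}{1+\lambda(z)+zs}=-c_0\frac{\lambda(z)}{z}.
$$
This proves the first claim.

Suppose now that $\lambda$ is entire. Let $\mathcal G(\zeta)=\int(\zeta-s)^{-1}d\varpi(s)$ and $\mathcal Z(z)=(1+\lambda(z))/z$. Since $\varpi$ is even, \eqref{disp} says that $\mathcal G(\mathcal Z(z))=z$ for small $z\neq0$. Hence $\mathcal Z(\mathcal G(\zeta))=\zeta$ for large $\zeta$, and by analytic continuation for all $\zeta>1$.

Because $1-\hat q^1\ge\frac12(q^0)^{-2}$, both $\mathcal G$ and $\mathcal G'$ have finite limits as $\zeta\downarrow1$. The limit $z_*$ of $\mathcal G$ is positive, and $\mathcal Z'(z_*)\ne0$ by the chain rule. The local inverse of $\mathcal Z$ at $z_*$ therefore extends $\mathcal G$ holomorphically to a full neighborhood of $\zeta=1$. By the Stieltjes inversion formula, $\varpi$ vanishes near $1$, which is false.
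\end{proof}

\subsection{Upper bound}
\begin{proposition}\label{upper}
Consider hard spheres or \eqref{AW}, with the norm of Proposition \ref{lin} (3). Let $W$ be real analytic near $0$, and let $\sum\eps^nH_n(t,x)$ be the normal solution with rate $1$. Then the series $H_n$ converge on a common ball of $\mathbb C^4$, on which $\|H_n(t,x)\|\le C^{n+1}n!$.
\end{proposition}
\begin{proof}
Write $f\ll\Theta$ if the norm of each coefficient of $f$ is at most the corresponding coefficient of $\Theta$. Let $B=6C_0$ and $\zeta=Bt+x_1+x_2+x_3$. For constants $A,S\geq1$ to be chosen, set
$$
\Theta=\sum_{i+n\ge1}\binom{i+n}{n}\frac{n!}{(i+n)^2}\,(A\zeta)^i(S\eps)^n .
$$
We claim that
\begin{equation}\label{maj}
\eps\,\partial_\zeta\Theta\ll\frac AS\,\Theta,\qquad\Theta^2\ll7\,\Theta.
\end{equation}
For the first relation, note that $\eps\partial_\zeta$ maps the term with indices $(i+1,n-1)$ to $A/S$ times the term with indices $(i,n)$. The second follows from
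$$
\sum_{n_1+n_2=n}\binom{d_1}{n_1}\binom{d_2}{n_2}n_1!\,n_2!\le\binom{d_1+d_2}{n}n!,\qquad \sum_{\substack{d_1+d_2=d\\ d_1,d_2\geq1}}\frac1{d_1^2d_2^2}\le\frac7{d^2}.
$$

We now fix three constants in turn.
\begin{itemize}
\item Choose $\varsigma>0$ so small that $\sum_{j\ge2}(2C_0\varsigma)^j7^{j-1}\le\varsigma/2$.
\item Choose $A$ so large that $\ell(W-\bW)\ll\frac\varsigma2\,\Theta|_{t=0}$. This is possible because $W-\bW$ is analytic and vanishes at $0$.
\item Choose $S\ge4C_0(B+3)A$.
\end{itemize}
We prove that $Pf\ll\varsigma\Theta$ and $(I-P)f\ll\varsigma\Theta$ by induction, in the order used in Proposition \ref{normal}. Each step involves only earlier coefficients, and for these $f\ll2\varsigma\Theta$.

By \eqref{maj}, the relevant coefficients of $\Psi(f)$ and $L^{-1}\Gamma(f)$ are bounded by those of $\frac\varsigma2\Theta$. Those of $\eps L^{-1}Df$ are bounded by those of
$$
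2\varsigma C_0(B+3)\,\eps\partial_\zeta\Theta\ll\tfrac\varsigma2\,\Theta.
$$
This handles \eqref{a} and \eqref{c}. The right-hand side of \eqref{b} is bounded by $6C_0\varsigma\,\partial_\zeta\Theta=\varsigma\,\partial_t\Theta$, which closes the induction.

Consequently the coefficient of $\eps^n$ in $f$ is majorized by $2\varsigma S^nn!\,(1-A\zeta)^{-n-1}$. The proposition follows on any ball on which $B|t|+|x_1|+|x_2|+|x_3|\le1/(2A)$.
\end{proof}

\section{Proof of the main results}
\subsection{Proof of Theorem \ref{main1}}
First let $\phi(x)=x$. By \eqref{ident}, Lemma \ref{proj}, and Proposition \ref{top} with $m=2+\gamma$,
\begin{equation}\label{lead}
F_n[W_a]=a^{n-1}\,\Pi_n(2+\gamma)\,L^{-n}\Sigma+\text{terms of degree at most }n-2\text{ in }a.
\end{equation}
For general $\phi$, each additional monomial contains a derivative of $a\phi$ of order at least three. It has weight $n$, so its degree in $a$ is at most $n-2$. Thus \eqref{lead} remains true.

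Suppose $\sigma(0)\ne0$. By \eqref{moments}, \eqref{lead} and Lemma \ref{jensen}, the function $p_n(a)=\sigma(0):\mathsf P_n[W_a]$ is a polynomial of degree $n-1$. Its leading coefficient satisfies
$$
|\ell_n|\ge\theta\,\langle\Sigma_1,\Sigma_1\rangle\,\Pi_n(2+\gamma)\,\tau_1^n.
$$
The ratio of consecutive terms of $\Pi_n(m)/n!$ is $(nm-1)/(n+1)$, which tends to $m$. Hence
$$
\liminf_{n\to\infty}(|\ell_n|/n!)^{1/n}\ge(2+\gamma)\tau_1 .
$$
Since $\Lambda(p_n(a))\le\Lambda(\mathsf P_n[W_a])$, Lemma \ref{poly} gives the capacity bound in (1). Letting $r\to0$ shows that $\{a:\Lambda(\mathsf P_n[W_a])=0\}$ has capacity zero. Part (2) follows in the same way from $p_n(a)=\nabla\theta(0)\cdot\mathsf q_n[W_a]$.

For (3), fix $y\in\mathbb T^3$ and let $\phi_y(x)=(\sin(x_j-y_j))_{j=1,2,3}$. Decompose the finite-dimensional set of admissible fields into lines parallel to $(0,\phi_y,0)$. The quantities $\sigma(y)$ and $\nabla\theta(y)$ are constant on each line, and both are nonzero on almost every line. By (1), (2) and translation invariance, both series diverge factorially at $y$ for almost every $W$. The growth rates are Borel functions of $(W,y)$, so Fubini's theorem gives (3). \qed

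\subsection{Proof of Theorem \ref{main2}}
The sums $H_n$ in Proposition \ref{upper} converge in $X_3$, and by \eqref{formal} they solve Hilbert's hierarchy with the stated initial conditions. The norm of $X_3$ dominates $\|\cdot\|_*$. Together with \eqref{ident}, this proves (1).

For (2), choose a component of $\mathsf P_n[W]$ or $\mathsf q_n[W]$ with positive growth rate. It equals $f_n(0,0)$, where
$$
f_n(t,x)=\int\psi(v)H_n(t,x,v)\,dv
$$
and $\psi$ is a fixed polynomial of degree at most three. The $f_n$ are holomorphic, and $|f_n|\le C\|H_n\|_*$. Lemma \ref{spread} completes the proof. \qed

\subsection{Proof of Theorem \ref{main3}}
The derivatives of $W_\xi$ at $0$ of order at most $n$ depend only on $\xi_1,\dots,\xi_n$. The variable $\xi_n$ enters only through $\partial_1^nU^3(0)$, with coefficient $\delta^nn!$. By Lemma \ref{shear},
$$
T_n^{13}[W_\xi]=-c_0\lambda_{n+1}\delta^nn!\,\xi_n+Y_n(\xi_1,\dots,\xi_{n-1})
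$$
for some polynomial $Y_n$. Conditioning on $\xi_1,\dots,\xi_{n-1}$, we see that the event
$$
|T_n^{13}[W_\xi]|<n^{-2}\,c_0|\lambda_{n+1}|\,\delta^nn!
$$
has probability at most $n^{-2}$. By the Borel-Cantelli lemma, almost surely only finitely many of these events occur. Hence
$$
\Lambda(T_n^{13}[W_\xi])\ge\delta\limsup_{n\to\infty}|\lambda_n|^{1/n}>0\qquad\text{almost surely.}
$$
If $W$ is real analytic, so is $W_\xi$, and the upper bound follows from Proposition \ref{upper} and \eqref{ident}. \qed

\end{document}
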